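\documentclass[11pt]{article}
\usepackage[width=16.5cm, height=23cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\one{\mathbf 1}
\def\lev{\operatorname{lev}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Exponential mixing for a density-one set of parameters\\ in alternating shear flows and standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Periodic stirring folds unstable manifolds into tangency with stable ones, and such tangencies generate islands of unmixed fluid. It has long been conjectured that, for most large values of the stirring parameter, there are nevertheless no islands at all. This article proves that conclusion, together with exponential mixing, for a dense set of velocity profiles. Every $C^2$ profile, including the sine, has an arbitrarily small $C^{1,\beta}$ correction for which the alternating shear flow mixes the entire torus exponentially fast, for a set of switching periods of density one. Here $\beta>0$ is a small absolute constant, and the correction does not depend on the period. The standard map with the corrected profile is likewise exponentially mixing, with every periodic orbit hyperbolic, for a density-one set of kick strengths, although it has islands at arbitrarily large kick strengths. As an application, every smooth steady parallel flow becomes an exponential mixer under an arbitrarily weak time-periodic agitation.
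\end{abstract}

\section{Introduction}
\label{sec:intro}

Stable and unstable manifolds organise transport in unsteady flows, and the principal reason for wishing to control them is to make a laminar flow mix. Balasuriya \cite{bal} showed that their local directions respond to the accumulated velocity shear, and used this to steer them in nearly autonomous flows; see also \cite{bpg}. That theory is perturbative, and concerns one hyperbolic trajectory. To mix {\em all} of the fluid, one must keep the stable and unstable directions under control along all trajectories at once. The obstacle is folding. A periodic shear profile has turning points, near which the two directions become tangent. Stretching is undone at a tangency, and a trajectory which returns to tangencies too often may be surrounded by an island.

There are two classical test cases on the torus: the alternating sine flow \cite{pierre}, and the standard map. Table~\ref{table:known} summarises the position for alternating shears. Exponential mixing has been proved when the protocol is drawn afresh at random in every period \cite{bcg,cooperman}. It has also been proved for periodic protocols with piecewise linear profiles \cite{elm,msw}, whose corners jump over the tangency, so that the dynamics is uniformly hyperbolic. The theorem of Elgindi, Liss and Mattingly \cite{elm} is the closest antecedent of this article. Among related constructions are periodic mixers of lower regularity \cite{ez}, $C^{1,\beta}$ surface maps with polynomial mixing \cite{pss}, and a smooth steady mixer in three dimensions \cite{jz}.

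\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|c|} \hline
{\bf Protocol} & {\bf Profile} & {\bf Parameters} & {\bf Source} \\ \hline
Random & Sine & Almost every sequence & \cite{bcg,cooperman} \\ \hline
Periodic & Tent (Lipschitz) & Large even integers & \cite{elm} \\ \hline
Periodic & $C^{1,\beta}$, near any $C^2$ profile & Density one & Theorem~\ref{theorem:main} \\ \hline
\end{tabular}
\caption{Exponential mixing by alternating shears.}
\label{table:known}
\end{table}

For the standard map, positive metric entropy at all large parameters has recently been established \cite{openai,slij}. This gives chaos on a set of positive area. Whether the {\em whole} torus is mixed is a different question, since islands do exist for a residual set of large parameters \cite{duarte}. The conjecture is that they are absent, and the map ergodic, for most parameters in the sense of measure \cite{carleson,gl}. This would be an area-preserving counterpart of the theorems of Jakobson \cite{jakobson} and of Benedicks and Carleson \cite{bc}. Exponential mixing is known if random phases are inserted at each step \cite{ls}.

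Theorem~\ref{theorem:main} establishes the conjectured picture, with exponential mixing, in both families after one arbitrarily small correction of the profile. The corrected systems are deterministic and continuously differentiable, and the parameter is the usual one. The correction is only of class $C^{1,\beta}$, with $\beta$ small. The conjecture for the exact sine, and the existence of a $C^\infty$ time-periodic exponential mixer on the two-torus, are not settled here.

Section~\ref{sec:theory} develops the theory. The corrected shear, built in Section~\ref{sec:profile}, is a devil's staircase. Section~\ref{sec:directions} shows that the heights of its steps can be chosen so that a visit to a narrow step loses only a controlled amount of stretching. This is a multiscale avoidance of resonances, in the spirit of \cite{fs,young97}. Section~\ref{sec:returns} shows that, for most values of a uniform drift, {\em no} trajectory visits narrow steps too often. The idea of excluding parameters comes from \cite{jakobson,bc}. The folds here are whole curves, however, so there is no finite list of critical orbits to follow. All itineraries are instead treated together, by a weighted count modelled on Kraft's inequality in coding theory. Section~\ref{sec:mixing} deduces mixing by coupling unstable segments, a method from \cite{young99,cm}. Section~\ref{sec:implementation} gives the applications. The longer proofs are in the appendices, and do not use any of the results just cited.

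\section{Theoretical framework}
\label{sec:theory}

Let $\T=\R/\Z$. For a profile $g:\T\to\R$, a parameter $k>0$ and a sign $\sigma=\pm1$, consider the area-preserving map of $\T^2$ given by
\begin{equation}
f(x,y)=\bigl(y,\ \sigma x+(1-\sigma)y+k\,g(y)\bigr).
\label{eq:map}
\end{equation}
If $\sigma=1$, then $f^2$ results from running the shear flow $(g(y),0)$ for time $k$, and then $(0,g(x))$ for time $k$. If $\sigma=-1$, then $f$ is the standard map with kick $kg$.

\begin{hypothesis}
\label{hyp}
A profile $h\in C^2(\T)$ and a tolerance $\mu>0$ are given. The constants
\[
\eps=10^{-8},\qquad A=10^8,\qquad B=10^4,\qquad \beta=\eps^3/(2A^2)
\]
are fixed throughout.
\end{hypothesis}

No nondegeneracy is required of $h$, and the constants have not been optimised. Below, $C$ denotes constants depending only on $h$, and $k$ is always assumed large in terms of $h$ and $\mu$.

\begin{theorem}[Exponential mixing for most parameters]
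\label{theorem:main}
Under Hypothesis~\ref{hyp}, there exist $g\in C^{1,\beta}(\T)$ with $\|g-h\|_{C^{1,\beta}}<\mu$, and a set $\mathcal E\subset(0,\infty)$ whose Lebesgue measure satisfies
\[
|\mathcal E\cap(0,\kappa)|=\mathcal O(\kappa^{1-\eps/2})\quad\text{as }\kappa\to\infty,
\]
such that the following hold for every $k\notin\mathcal E$ and both signs $\sigma$.
\begin{itemize}
\item[(a)] For all $\varphi,\psi\in C^1(\T^2)$ and $n\ge0$,
\[
\left|\int\varphi\,(\psi\circ f^n)-\int\varphi\int\psi\right|\le k^{1-\eps n}\,\|\varphi\|_{C^1}\|\psi\|_{C^1}.
\]
\item[(b)] The upper Lyapunov exponent of $f$ is at least $(1-6\eps)\log k$ at almost every point, and at every periodic point.
\end{itemize}
\end{theorem}

The proof is assembled at the end of Section~\ref{sec:mixing}.

\begin{remark}\normalfont
The rate $\eps\log k$ in (a) has the optimal order in $k$. This is seen by taking $\psi=\varphi\circ f^{-n}$, whose $C^1$ norm is at most $(Ck)^n\|\varphi\|_{C^1}$.
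\end{remark}

\subsection{The corrected shear profile}
\label{sec:profile}

The profile will be selected at random, once and for all. Fix a large $\alpha_0$, and put
\[
\alpha_i=A^i\alpha_0,\qquad N_i=\lceil e^{\alpha_i}\rceil,\qquad w_i=e^{-\alpha_i/\eps^3}.
\]
Interpolate $h$ linearly at the multiples of $1/N_0$. Break each edge at its midpoint, replacing its slope $\bar s$ by $\bar s+s'$ on one half and $\bar s-s'$ on the other. Here $s'\in\{e^{-\alpha_0},2e^{-\alpha_0}\}$ is chosen so that neither slope vanishes. The slopes of this polygon differ from $h'$ by at most $Ce^{-\alpha_0}$.

The closed intervals of length $w_1$ centred at its $2N_0$ vertices are the {\em strips} of generation $1$. The open intervals between them are the {\em pieces} of generation $0$, and they keep the slopes of the polygon. Inductively, a strip of generation $i\ge1$ is flanked by two pieces, with slopes $s_-$ and $s_+$. Place in it $N_i+1$ equally spaced strips of generation $i+1$ and length $w_{i+1}$, the outer two sharing its endpoints. The $N_i$ gaps are pieces of generation $i$. The $j$th is given the slope
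\[
s_-+\frac{j}{N_i+1}(s_+-s_-)+\zeta ,
\]
where the variables $\zeta$, one for each piece, are independent and uniform on $[0,e^{-\alpha_i}]$.

By induction, the slopes flanking a strip of generation $i+1\ge2$ differ by at most $2e^{-\alpha_i}$. Hence all slopes within or adjacent to a strip of generation $i\ge1$ lie in an interval of length $Ce^{-\alpha_{i-1}}$. They therefore extend to a continuous function $s$ on $\T$, with $|s-h'|\le Ce^{-\alpha_0}$.

The integral of $s$ is $\mathcal O(N_0w_1)$. At a midpoint vertex the slope jumps by at least $2e^{-\alpha_0}$. Translating one such strip, with its contents, by $\mathcal O(N_0^2w_1)$ thus makes $\int s=0$ without altering any slope. Having done this, set
\begin{equation}
g_0(x)=h(0)+\int_0^xs,\qquad g=g_0+c,
\label{eq:g}
\end{equation}
where $c$ is uniform on $[0,e^{-\alpha_0}]$ and independent of the $\zeta$.

An interval $[x,y]$ with length in $[w_{i+1},w_i]$, $i\ge1$, meets at most one strip of generation $i$. Since $w_{i+1}^\beta=e^{-\alpha_{i-1}/2}$,
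\[
|s(x)-s(y)|\le Ce^{-\alpha_{i-1}}\le Ce^{-\alpha_0/2}|x-y|^\beta .
\]
For longer intervals the bound on $|s-h'|$ suffices. Consequently $\|g-h\|_{C^{1,\beta}}\le Ce^{-\alpha_0/2}$ for every outcome, and $\alpha_0$ is fixed so that this is less than $\mu$.

For a given $k$, it is convenient to express all scales as powers of $k$. Let $i_0$ be the largest $i$ with $\alpha_i\le\eps\log k$. Pieces of generation at most $i_0$ have {\em level} $0$. For $m\ge1$, pieces and strips of generation $i_0+m$ have level $m$. Put $a_0=d_0=0$ and
\[
a_m=\alpha_{i_0+m}/\log k,\qquad d_m=a_m/\eps^3\qquad(m\ge1),
\]
so that $a_1>\eps$ and $a_{m+1}=Aa_m$. There are at most $e^{2\alpha_i}$ strips of generation $i+1$, and equally many pieces of generation at most $i$. This has three consequences.
\begin{itemize}
\item There are at most $k^{2\eps}$ pieces of level $0$, and at most $k^{2a_m}$ of level $m\ge1$.
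\item There are at most $k^{a_m}$ strips of level $m$, each of length $k^{-d_m}$.
\item Their union $\mathcal S_m$ has measure at most $k^{-d_m/2}$. Its complement consists of the pieces of level less than $m$.
\end{itemize}

Represent $\T$ by a half-open unit interval $\mathbb I$ starting at the left endpoint of a strip of generation $1$. Orbits of (\ref{eq:map}) are then sequences in $\mathbb I$ satisfying
\begin{equation}
x_{j+1}=\sigma x_{j-1}+G(x_j)+b-\nu_j,\qquad G(x)=(1-\sigma)x+kg_0(x).
\label{eq:orbit}
\end{equation}
Here the {\em drift} $b\in[0,1)$ is $kc$ modulo $1$, and the $\nu_j$ are integers with $|\nu_j|\le Ck$. Note that $|G'|+1\le\Lambda:=k^{1+\eps}$.

\subsection{Local stable and unstable manifold directions}
\label{sec:directions}

Pieces will be treated as letters, and the symbol $t$ will denote both a piece and the value of $G'$ on it. For a word $w=t_1\cdots t_n$, write
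\[
|w|=n,\qquad \lev w=\max_j\lev t_j,\qquad a(w)=\sum_ja_{\lev t_j}.
\]
Subwords always consist of consecutive letters.

The linearisation of (\ref{eq:orbit}) along $w$ is the $n\times n$ tridiagonal matrix $H_w$ with $t_j$ on the diagonal, $\sigma$ below it and $-1$ above it. Let $K(w)=\det H_w$, so that $|K(w)|\le\Lambda^{|w|}$. Along an orbit with $x_j\in t_j$, the stretching factors $K_n=\partial x_n/\partial x_0$ at fixed $x_{-1}$ satisfy
\begin{equation}
K_{n+1}=t_nK_n+\sigma K_{n-1},\qquad K_{-1}=0,\quad K_0=1,
\label{eq:variation}
\end{equation}
and hence $K_n=K(t_0\cdots t_{n-1})$.

Let $r^-(u)$ be the last diagonal entry of $H_u^{-1}$, and $r^+(v)$ the first diagonal entry of $H_v^{-1}$. With $\one=(1,\dots,1)^\top$, let $S^-(u)$ be the last entry of $H_u^{-1}\one$, and $S^+(v)$ the first entry of $H_v^{-1}\one$. For the empty word, $K=1$ and $r^\pm=S^\pm=0$. Taking a Schur complement gives
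\begin{equation}
K(utv)=K(u)K(v)\bigl[t+\sigma r^-(u)+\sigma r^+(v)\bigr].
\label{eq:schur}
\end{equation}
Up to sign, the bracket is the difference in slope between the finite-time unstable direction determined by the past $u$, and the stable direction determined by the future $tv$. Thus the local shear $t$ sets the angle between the manifolds, as in \cite{bal}, and a small angle means a loss of stretching. The quantity
\[
\Phi(u,v)=1-\sigma S^-(u)+S^+(v)
\]
will measure how an orbit responds to a change in the drift.

Call a word {\em admissible} if
\begin{itemize}
\item[(W1)] for each $m\ge1$, every subword of length at most $d_m/10$ has at most two letters of level $\ge m$;
\item[(W2)] every subword $v$ satisfies $a(v)\le B\,(\eps^3|v|+a_{\lev v})$.
\end{itemize}
This notion does not depend on the slopes, and it passes to subwords.

\begin{theorem}[Separation of manifold directions]
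\label{theorem:slopes}
Fix $k$ and $\sigma$. With probability at least $1-200k^{-\eps}$ over the $\zeta$,
\begin{equation}
|K(w)|\ge k^{(1-5\eps)|w|-200a(w)}
\label{eq:K}
\end{equation}
for all admissible $w$, every letter of level $0$ has $|t|\ge k^{1-5\eps}+2$, and
\begin{equation}
|\Phi(u,v)|\ge\tfrac12k^{-300a_m}
\label{eq:Phi}
\end{equation}
for all $m\ge0$ and all admissible $u,v$ of level at most $m$.
\end{theorem}

\begin{proof}
See Appendix~\ref{app:slopes}.
\end{proof}

Combining (\ref{eq:K}) with (W2) shows that
\begin{equation}
|K(w)|\ge k^{(1-6\eps)|w|-a_m}\quad\text{for admissible $w$ with }\lev w<m.
\label{eq:Kshort}
\end{equation}

\subsection{Controlling returns to the folds}
\label{sec:returns}

The {\em itinerary} of an orbit segment lying in pieces is the word formed by those pieces. The next result concerns all orbits, which is essential because an island may be arbitrarily small.

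\begin{theorem}[Controlling returns]
\label{theorem:returns}
Suppose the conclusions of Theorem~\ref{theorem:slopes} hold. Then, for all $b\in[0,1)$ outside a set of measure at most $1/k$,
\begin{itemize}
\item[(a)] for each $m\ge1$, no orbit segment of length at most $d_m/10$ visits $\mathcal S_m$ three times;
\item[(b)] every itinerary is admissible.
\end{itemize}
\end{theorem}

\begin{proof}
See Appendix~\ref{app:returns}.
\end{proof}

\subsection{Decay of correlations}
\label{sec:mixing}

\begin{theorem}[Mixing]
\label{theorem:mixing}
Suppose the conclusions of Theorem~\ref{theorem:slopes} hold, and $b$ satisfies (a) and (b) of Theorem~\ref{theorem:returns}. Then $f$ has properties (a) and (b) of Theorem~\ref{theorem:main}.
\end{theorem}

\begin{proof}
See Appendix~\ref{app:mixing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Take $g$ as in (\ref{eq:g}). Let $\mathcal E$ consist of a bounded initial interval, together with all $k$ for which (a) or (b) fails for either sign. This is a Borel condition on $(g,k)\in C^1(\T)\times(0,\infty)$.

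For fixed large $k$, the drift $b$ is independent of the $\zeta$ and has density at most $2$. Theorems~\ref{theorem:slopes}--\ref{theorem:mixing} therefore give $\mathbb P(k\in\mathcal E)\le500k^{-\eps}$. By Fubini's theorem, $\int_{\mathcal E}k^{-1+\eps/2}\,\mathrm dk$ has finite expectation, and so is finite for almost every $g$. This integral bounds $\kappa^{-1+\eps/2}|\mathcal E\cap(0,\kappa)|$ for every $\kappa$.
\end{proof}

\section{Implementation}
\label{sec:implementation}

Call an incompressible velocity field an {\em exponential mixer} if there are $C',\gamma>0$ such that every mean-zero scalar $\rho$ which it transports obeys $\|\rho(t)\|_{H^{-1}}\le C'e^{-\gamma t}\|\rho(0)\|_{H^1}$. In this section $t$ is time, $g$ and $\mathcal E$ are those constructed above, and $\chi\ge0$ is a smooth function of integral $1$ supported in $(0,1)$.

\subsection{Alternating shear flows}

\begin{corollary}
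\label{cor:shear}
For $k\notin\mathcal E$, the field of period $2k$ given on $0\le t<2k$ by
\[
\chi(t/k)\,(g(y),0)+\chi(t/k-1)\,(0,g(x))
\]
is an exponential mixer.
\end{corollary}

\begin{proof}
The period map is $f^2$. Truncate the Fourier series of $\varphi\in H^1$ at frequency $M$. The truncation has $C^1$ norm at most $CM\|\varphi\|_{H^1}$, and the remainder has $L^2$ norm at most $\|\varphi\|_{H^1}/M$. Theorem~\ref{theorem:main}(a) with $M=k^{\eps n/3}$ therefore bounds correlations under $f^n$ by $Ck^{1-\eps n/3}\|\varphi\|_{H^1}\|\psi\|_{H^1}$. Duality gives the claim at multiples of the period. It extends to all times because the flow maps within a period are area-preserving and uniformly bi-Lipschitz.
\end{proof}

With $h(x)=\sin2\pi x$, this is the sine flow with fixed phases and a slightly corrected profile.

\subsection{A nearly autonomous example}

The next result returns to the setting of \cite{bal}, in which a steady flow is weakly agitated.

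\begin{corollary}
For every $U\in C^\infty(\T)$ there are time-periodic incompressible fields $u$, with $\sup_t\|u(\cdot,t)\|_{C^{1,\beta}}$ arbitrarily small, such that $(U(y),0)+u$ is an exponential mixer.
\end{corollary}

\begin{proof}
Fix $k\notin\mathcal E$ and a large integer $M$. Choose $\lambda\in[0,1/M)$ with $M(\lambda+\int U)\in\Z$. The flow $\Psi_t$ of the steady field $v=(U(y)+\lambda,1/M)$ satisfies $\Psi_M=\mathrm{id}$. For $|t|\le1$, its first three derivatives are bounded independently of $M$.

Let $Z$ be $(kg(y),0)$ or $(0,kg(x))$. The time-$M$ map of $v+M^{-1}\chi(t)(\Psi_t)_*Z$ is exactly the time-$1/M$ map of $Z$. Run $M$ such cycles with the first $Z$, then $M$ with the second, and repeat. The agitation is $\mathcal O(1/M)$ in $C^{1,\beta}$, and the period map is $f^2$. The proof of Corollary~\ref{cor:shear} now applies.
\end{proof}

\subsection{The standard map}

For $\sigma=-1$ and $k\notin\mathcal E$, the standard map with kick $kg$ is ergodic, and all its periodic orbits are hyperbolic. The exclusion of parameters cannot be avoided, as the following argument shows.

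Almost surely no piece has zero slope, so it may be assumed that $g$ is not constant on any interval. Let $\bar x$ be a global extremum of $g$ with $g(\bar x)\ne0$. Then $g'(\bar x)=0$, and $g'$ takes negative values arbitrarily near $\bar x$. The pieces are dense, so for each large $\kappa$ there is a point $x$ in a piece with
\[
|g(x)|\ge|g(\bar x)|/2\qquad\text{and}\qquad-2<\kappa g'(x)<-1.
\]
Choose $k\in[\kappa,2\kappa]$ with $kg(x)\in\Z$. Then $(x,x)$ is a fixed point, near which $f$ is affine with trace $2+kg'(x)\in(-2,1)$. It is surrounded by invariant ellipses, and this persists for nearby $k$. Thus intervals of parameters with islands occur arbitrarily far out.

\section{Concluding remarks}

This article has shown that a small modification of the shear can control stable and unstable directions well enough to mix the whole domain exponentially. It does so for a density-one set of parameters, in families where mixing can fail at arbitrarily large parameters. Two controls are used: the values of the shear regulate the angle between the manifolds, and the drift regulates how often small angles recur. Because of the second control, $g$ need not have zero mean even if $h$ does.

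The method relies on $a_m\ll d_m$. A visit to a strip of width $k^{-d_m}$ loses only a factor $k^{\mathcal O(a_m)}$ of stretching, and this leaves room for the crude constants of Appendix~\ref{app:returns}. For a $C^2$ profile, an angle of size $\theta$ persists over a width at least comparable to $\theta$, and that room disappears. The smooth problem will require a much sharper count of returns.

\appendix

\section{Proof of Theorem~\ref{theorem:slopes} (Separation of manifold directions)}
\label{app:slopes}

Two elementary facts are needed. First, whenever $K(v)K(vt)\ne0$,
\begin{equation}
|r^+(vt)-r^+(v)|=\frac1{|K(v)K(vt)|},\qquad
|S^+(vt)-S^+(v)|\le\frac{(|v|+1)\Lambda^{|v|}}{|K(v)K(vt)|}.
\label{eq:telescope}
\end{equation}
Indeed, when $H_{vt}\eta=\phi$ is solved, the first entry of $\eta$ differs from that for the truncated system by $\pm\eta_{|v|+1}/K(v)$. The last row of $H_{vt}^{-1}$ consists of the numbers $\pm K(v')/K(vt)$, with $v'$ running through the prefixes of $v$. Taking $\phi=(1,0,\dots,0)^\top$ and $\phi=\one$ gives (\ref{eq:telescope}). The mirror statements hold for $r^-$ and $S^-$.

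Second, let $Q$ be a polynomial which is affine in each of $p$ variables, and let $Q_{\rm top}\ne0$ be the coefficient of their product. Substitute for the variables members of an independent family, each uniform on an interval of length $\lambda$, with repetitions allowed. Then
\begin{equation}
\mathbb P\bigl(|Q|<\theta^p|Q_{\rm top}|\bigr)\le2p\,\theta/\lambda .
\label{eq:smallball}
\end{equation}
To see this, regard $Q$ as a polynomial in one of the random variables, substituted $p_1$ times. Its leading coefficient $Q_1$ is a polynomial of the same kind in the others, with the same top coefficient. Unless the chosen variable is within $\theta$ of one of the $p_1$ roots, $|Q|\ge\theta^{p_1}|Q_1|$. Induction gives (\ref{eq:smallball}).

\medskip\noindent{\em Level $0$.} Given the earlier generations, each random slope $s$ of level $0$ has density at most $k^\eps$. The slopes of generation $0$ are fixed and nonzero. So with probability at least $1-2k^{-\eps}$, all slopes of level $0$ have $|s|\ge k^{-4\eps}$, and hence $|t|\ge k^{1-5\eps}+2$. For words of level $0$, the recursion (\ref{eq:variation}) now gives (\ref{eq:K}). Diagonal dominance gives $|S^\pm|\le k^{-1+5\eps}$, and hence (\ref{eq:Phi}).

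\medskip\noindent{\em Short words.} Let $m\ge1$. Condition on the lower levels, and assume the conclusions for them. Put $a=a_m$ and $R=\lceil a/\eps\rceil$, so that $a\le\eps R\le2a$. Call a word {\em short} if it is admissible, has level at most $m$, and has length at most $3R$.

By (W1), a short word $w$ has $p\le2$ letters of level $m$. Deleting them leaves at most three blocks $z$. By (W2), these satisfy $\sum a(z)\le3B(\eps^3R+a_{m-1})\le a/200$. Therefore
\begin{equation}
\prod_z|K(z)|\ge k^{|w|-p-31a}.
\label{eq:blocks}
\end{equation}
To count short words, give each letter of level $l$ the weight $k^{-3\eps-3a_l}$. These weights sum to at most $1/2$, so their products over all words sum to at most $2$. A short word has weight at least $k^{-25a}$. Hence there are at most $2k^{25a}$ short words.

Two families of determinants will be considered, as polynomials in their diagonal entries of level $m$.
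\begin{itemize}
\item[(i)] The first is $K(w)$, for short $w$. Its top coefficient is $\prod_zK(z)$.
\item[(ii)] The second is $K(u)K(v)\Phi(u,v)$, for short $u$ and $v$. This is the determinant of $H_{utv}$ with the column of $t$ replaced by $\one$. Deleting the rows and columns of level $m$ in $u$ and $v$ leaves a block triangular matrix. So the top coefficient is $\Phi(\hat u,\hat v)\prod_zK(z)$. Here $z$ runs through the blocks of both words, $\hat u$ is the last block of $u$, and $\hat v$ is the first block of $v$; blocks may be empty.
\end{itemize}
The letters of level $m$ are independent and uniform on intervals of length $k^{1-a}$. Apply (\ref{eq:smallball}) with $\theta=k^{1-52a}$ and $p\le4$. Outside an event of probability $6k^{50a}\cdot8k^{-51a}=48k^{-a}$, all these polynomials satisfy $|Q|\ge\theta^p|Q_{\rm top}|$. Assume this from now on. In particular,
\begin{equation}
|K(w)|\ge k^{|w|-135a}\quad\text{for short }w.
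\label{eq:short}
\end{equation}

\medskip\noindent{\em Proof of (\ref{eq:K}) at level $m$.} Use induction on the length. Write an admissible word of level $m$ as $utv$, with $t$ of level $m$. Let $u'$ and $v'$ consist of the $R$ letters of $u$ and $v$ nearest to $t$, or of all their letters if there are fewer. By (\ref{eq:schur}) and (\ref{eq:short}),
\[
|t+\sigma r^-(u')+\sigma r^+(v')|\ge k^{1-139a}.
\]
The induction hypothesis, (W2) and $a\le\eps R$ give
\begin{equation}
|K(z)|\ge k^{0.9|z|}\quad\text{for subwords $z$ of $u$ or $v$ with }|z|\ge R.
\label{eq:long}
\end{equation}
Summing (\ref{eq:telescope}) shows that replacing $u',v'$ by $u,v$ changes the bracket in (\ref{eq:schur}) by at most $k^{-R}$. Its modulus is thus still at least $k^{1-200a}$, and (\ref{eq:schur}) completes the induction.

\medskip\noindent{\em Proof of (\ref{eq:Phi}) at level $m$.} Let $u,v$ be admissible of level at most $m$, and truncate them to $u',v'$ in the same way. By (ii) and (\ref{eq:blocks}),
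\[
|\Phi(u',v')|\ge k^{-208a-62a-4a}\cdot\tfrac12k^{-300a_{m-1}}\ge\tfrac12k^{-275a}.
\]
Now (\ref{eq:long}) holds for these words also, and (\ref{eq:telescope}) gives $|\Phi(u,v)-\Phi(u',v')|\le k^{-R/2}$. This proves (\ref{eq:Phi}).

The total probability discarded is at most $2k^{-\eps}+48\sum_{m\ge1}k^{-a_m}\le200k^{-\eps}$. \hfill$\Box$

\section{Proof of Theorem~\ref{theorem:returns} (Controlling returns)}
\label{app:returns}

In this appendix, a letter records the integer $\nu_j$ in (\ref{eq:orbit}) as well as the piece containing $x_j$. Levels and admissibility refer to the pieces alone. Give a letter of level $l$ the weight $k^{-2-3a_l}$. These weights sum to at most $1/2$, so
\begin{equation}
\sum_wk^{-2|w|-3a(w)}\le2 .
\label{eq:kraft}
\end{equation}
Put $L_m=\lceil d_m\rceil$. Under (W1), any $2L_m+1$ consecutive letters include at most $42$ of level $\ge m$, and any $L_m$ include at most $22$.

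\begin{lemma}[A visit to a strip determines the drift]
\label{lemma:drift}
Let $m\ge1$ and $1\le p,q\le L_m$. Let $(x_j)$ and $(x_j')$, $-p\le j\le q$, be orbit segments with drifts $b$ and $b'$. Suppose that
\begin{itemize}
\item[(i)] $x_0$ and $x_0'$ lie in the same strip of level $m$, and $\nu_0=\nu_0'$;
\item[(ii)] the segments have the same words $u$ on $-p<j<0$ and $v$ on $0<j<q$, both admissible and of level less than $m$;
\item[(iii)] either $q=L_m$, or $x_q$ and $x_q'$ lie in the same strip of level $m$; and similarly at $-p$.
\end{itemize}
Then $|b-b'|\le k^{-0.9d_m}$.
\end{lemma}

\begin{proof}
Put $\eta_j=x_j-x_j'$. For $0<j<q$, equation (\ref{eq:orbit}) gives $\sigma\eta_{j-1}+t_j\eta_j-\eta_{j+1}=-(b-b')$. Hence
\[
\eta_1=-(b-b')S^+(v)-\sigma r^+(v)\eta_0\pm\eta_q/K(v).
\]
By (\ref{eq:Kshort}), $|r^+(v)|\le\Lambda^{|v|}/|K(v)|\le k^{d_m/100}$. Together with (i), (iii) and (\ref{eq:Kshort}), this bounds each of the last two terms by $k^{-0.99d_m}$. Similarly $\eta_{-1}$ is within $2k^{-0.99d_m}$ of $-(b-b')S^-(u)$.

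At $j=0$, equation (\ref{eq:orbit}) gives $|\sigma\eta_{-1}-\eta_1+b-b'|\le\Lambda k^{-d_m}$. Therefore $|b-b'|\,|\Phi(u,v)|\le5k^{-0.99d_m}$, and (\ref{eq:Phi}) finishes the proof.
\end{proof}

For $m\ge0$, partition $[0,1)$ into half-open dyadic intervals of a common length in $[k^{-0.9d_m},2k^{-0.9d_m})$. Let $Q_m(b)$ be the one containing $b$. Three definitions are needed.
\begin{itemize}
\item A {\em window} of level $l\ge1$ is a word of length $2L_l+1$ and level $l$ whose central letter has level $l$.
\item Such a window is {\em $b$-possible} if its subwords of level less than $l$ are admissible, and it is an itinerary for some drift in $Q_l(b)$.
\item A word is {\em $b$-legal} if it satisfies (W1) and all windows occurring in it are $b$-possible.
\end{itemize}
Apply Lemma~\ref{lemma:drift} to a window of level $l$, stopping on each side at the nearest other letter of level $l$ or at the end. This shows that the window is $b$-possible on at most two of the intervals $Q_l$.

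Let $X(w)$ be the sum of $d_l$ over all occurrences of windows in $w$, where $l$ is the level of the window. Define
\[
\omega(w)=k^{X(w)/1000-2|w|-3a(w)},\qquad
Z_m(b)=\sum\{\omega(w):\ w\text{ is $b$-legal},\ \lev w\le m\}.
\]
Thus each window earns a reward, and the aim is to show that possible windows are too scarce for the rewards to make $Z_m$ large. Note that $Z_m(b)$ depends only on $Q_m(b)$.

It will be shown by induction that, after a set of measure at most $2k^{-0.4d_m}$ is discarded at each stage $m\ge1$, the remaining $b$ satisfy:
\begin{itemize}
\item[(I$_m$)] statement (a) of the theorem holds at levels up to $m$, every itinerary of level at most $m$ is admissible, and $Z_m(b)\le2k^{d_m}$.
\end{itemize}
This suffices, since $\sum_{m\ge1}2k^{-0.4d_m}\le1/k$. The case $m=0$ follows from (\ref{eq:kraft}). Assume (I$_{m-1}$).

\medskip\noindent{\em Step 1: triple visits.} If (a) fails at level $m$, take three consecutive visits to $\mathcal S_m$ within the offending segment. The words $u,v$ between them are admissible and of level less than $m$, with $|u|+|v|\le d_m/10$. By (W2) and (\ref{eq:kraft}), there are at most $4k^{d_m/5+Ba_m}$ such pairs. Including the three strips and the middle integer $\nu_0$, there are at most $k^{0.3d_m}$ configurations. By Lemma~\ref{lemma:drift}, discarding a set of measure $k^{-0.6d_m}$ eliminates them all. For the remaining $b$, every itinerary of level at most $m$ is $b$-legal.

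\medskip\noindent{\em Step 2: possible windows are scarce.} Define $\omega^-$ like $\omega$, but with no reward for windows of level $m$. Let $\mathcal U$ be the set of words of level at most $m$ which have at most $44$ letters of level $m$, and whose subwords of lower level are $b$-legal. This set depends only on $Q_{m-1}(b)$.

A window of lower level contains no letter of level $m$, so $\omega^-$ factorises at those letters. Hence
\begin{equation}
\sum_{w\in\mathcal U}\omega^-(w)\le\sum_{p=0}^{44}2^{-p}Z_{m-1}(b)^{p+1}\le k^{d_m/100}.
\label{eq:U}
\end{equation}
Let $V(b)$ be the part of this sum contributed by $b$-possible windows of level $m$. Its average over $Q_{m-1}(b)$ is at most
\[
k^{d_m/100}\cdot2|Q_m|/|Q_{m-1}|\le k^{-0.8d_m}.
\]
By Markov's inequality, $V(b)\le k^{-0.4d_m}$ after a further set of measure at most $k^{-0.4d_m}$ is discarded.

\medskip\noindent{\em Step 3: the bound on $Z_m$.} In a $b$-legal word $w$ of level at most $m$, select a maximal disjoint family of windows of level $m$, and write
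\[
w=z_0W_1z_1\cdots W_pz_p .
\]
By maximality, a letter of level $m$ in $z_i$ is among its first or last $L_m$ letters. Thus all the factors lie in $\mathcal U$, and $w$ contains at most $42p+44(p+1)$ windows of level $m$. The windows of lower level which straddle any one of the $2p$ cuts contribute at most $42\sum_{l<m}d_l\le d_m/2$ to $X(w)$. Therefore
\[
\omega(w)\le k^{(87p+44)d_m/1000}\prod_i\omega^-(z_i)\prod_i\omega^-(W_i).
\]
Summing with the aid of Step 2 gives
\[
Z_m(b)\le k^{0.054d_m}\sum_{p\ge0}k^{(0.087+0.01-0.4)pd_m}\le2k^{d_m}.
\]

\medskip\noindent{\em Step 4: admissibility.} Let $w$ be an itinerary of level exactly $m$. Since $\omega(w)\le Z_m(b)$,
\[
X(w)\le2000|w|+3000a(w)+2000d_m.
\]
Let $d(w)=a(w)/\eps^3$, which is the sum of $d_{\lev t}$ over the letters of $w$. The centres of windows contribute $X(w)$ to this sum. Any other letter of level $l\ge1$ is either among the first or last $L_l$ letters, or within $L_l$ of a letter of higher level.

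Letters of the first kind contribute at most $44\sum_{l\le m}d_l\le50d_m$. Those near a given letter of level $l'$ contribute at most $42\sum_{l<l'}d_l\le50d_{l'}/A$. Altogether,
\[
d(w)\le2000|w|+2050d_m+(3000\eps^3+50/A)\,d(w).
\]
Hence $d(w)\le B(|w|+d_m)$, which is the inequality in (W2). Subwords of itineraries are itineraries, so (I$_m$) follows. \hfill$\Box$

\section{Proof of Theorem~\ref{theorem:mixing} (Mixing)}
\label{app:mixing}

Divide each piece of length at least $k^{-1/2}$ into {\em long cells}, with lengths in $[k^{-1/2},2k^{-1/2}]$. These have level $0$. Every other piece is a {\em short cell}. Let $(x_{-1},x_0)$ be uniformly distributed, so that almost surely every $x_j$ lies in a cell. The {\em record} at time $n$ consists of $x_{-1}$, the cells of $x_0,\dots,x_n$, and $\nu_0,\dots,\nu_{n-1}$.

Given the record, $x_0$ is uniform on an interval, on which $x_j$ is affine with slope $K_j$ for $0\le j\le n$. These slopes are nonzero by (\ref{eq:K}), since itineraries are admissible. Thus $x_n$ is uniform on a subinterval $J_n$ of its cell, and $x_{n-1}=\rho_n(x_n)$ for an affine function $\rho_n$ of slope
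\[
r_n=K_{n-1}/K_n=r^-(t_0\cdots t_{n-1}).
\]
The unreduced next point $y=x_{n+1}+\nu_n$ is uniform on the interval
\[
Y_n=(\sigma\rho_n+G+b)(J_n),\qquad |Y_n|\le3k^{1/2+\eps}.
\]
The records therefore form a Markov chain. Its {\em step} $n$ draws $y$ uniformly from $Y_n$, and notes which integer translate of which cell contains it.

Call time $n$ {\em full} if $J_n$ is an entire long cell, and {\em good} if in addition $|r_n|\le1$. With $M_n=\max(|K_n|,|K_{n-1}|)$, the recursion (\ref{eq:variation}) gives
\begin{equation}
\Lambda^{-1}\le M_{n+1}/M_n\le\Lambda\quad\text{always},\qquad
M_{n+1}/M_n\ge k^{1-5\eps}\quad\text{at good times}.
\label{eq:growth}
\end{equation}
Also $|Y_n|\ge k^{1/2-5\eps}$ at good times. Define the {\em defect} $\delta_n$ to be $0$ if $n$ is good, and $1+200a_{\lev t_n}$ otherwise.

\begin{lemma}[Defects are rare]
\label{lemma:defects}
For $N\ge2/\eps$, with probability at least $1-2k^{-2\eps N}$,
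\begin{equation}
\sum_{n=0}^N\delta_n\le40\eps N\qquad\text{and}\qquad|K_n|\ge k^{(1-5\eps)n-\eps N}\quad(0\le n\le N).
\label{eq:typical}
\end{equation}
\end{lemma}

\begin{proof}
Let $m$ be least with $d_m>N$. The probability that one of $x_0,\dots,x_N$ lies in $\mathcal S_m$ is at most $(N+1)k^{-N/2}\le k^{-2\eps N}$. Work outside this event. Then (W2) gives $200a(t_0\cdots t_N)\le\eps N$, and (\ref{eq:K}) gives the bound on $K_n$.

If $|r_n|>1$, then $M_n\le M_{n-1}$. Since $M_N\ge k^{(1-6\eps)N}$, it follows from (\ref{eq:growth}) that this happens at most $7\eps N$ times.

It remains to bound the number $P$ of times which are not full. Fix $x_{-1}$. A record has at most $3k^{1+\eps}$ full continuations. It has at most two other continuations in long cells, and at most $4k^{1/2+\eps}$ in each short cell. Give a full continuation the weight $k^{-1-2\eps}$, and any other of level $l$ the weight $k^{-0.6-3a_l}$. These weights sum to at most $1$, and the same is true for the choice of the initial cell. So the products of weights, over all records at time $N$, sum to at most $1$.

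A record under consideration has weight at least $k^{-(1+2\eps)(N+1)+0.4P-\eps N}$. Its probability is at most $1/|K_N|\le k^{-(1-6\eps)N}$. If $P\ge30\eps N$, its probability is thus at most $k^{-2\eps N}$ times its weight. Summing over such records completes the proof.
\end{proof}

\noindent{\em Lyapunov exponents.} Since $K_N$ is an entry of $Df^N$, Lemma~\ref{lemma:defects} and the Borel--Cantelli lemma give Theorem~\ref{theorem:main}(b) almost everywhere. A periodic orbit avoids $\mathcal S_m$ for large $m$, by Theorem~\ref{theorem:returns}(a). For such an orbit, (\ref{eq:Kshort}) gives the same bound.

\medskip\noindent{\em The coupling.} Theorem~\ref{theorem:main}(a) is trivial for fewer than $1/\eps$ iterates. So fix an integer $T\ge1/\eps$, and put $n_0=\lfloor T/3\rfloor$ and $N=2T$. Run two copies of the chain, distinguishing the second by primes. They start independently, and their draws are independent except at the steps $n_0\le n<T$. At these steps the following rules apply.
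\begin{itemize}
\item[(1)] At step $n_0$, and after a failure, couple $y$ and $y'$ so as to maximise the probability that they agree modulo $1$.
\item[(2)] After a success, couple them so as to maximise the probability that they agree in $\R$.
\end{itemize}
A step is a {\em success} if the relevant agreement occurs, and a {\em failure} otherwise. Given the joint past, each copy has its correct transition law. The conditional probability $\pi_n$ of failure is the total variation distance between the two laws being coupled.

A {\em block} is an interval of steps $[p,n]$ which begins with rule (1), and whose only failure is at $n$. Call it {\em clean} if
\[
\sum_{j\in U}(\delta_j+\delta_j')\le|U|/1000\quad\text{for every integer interval $U$ with }[p,n]\subset U\subset[0,N].
\]

\begin{lemma}[Clean failures are unlikely]
\label{lemma:clean}
If $[p,n]$ is a clean block of length $\ell=n-p+1$, then $\pi_n\le k^{-\ell/5}$.
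\end{lemma}

\begin{proof}
Let $\Delta$ be the number of times in $[p,n+\ell]$ which fail to be good for at least one copy. Then $\Delta\le\ell/500$. If $\ell=1$, both copies are good at $n$. The laws of $y$ and $y'$ modulo $1$ are then within $k^{-1/2+5\eps}$ of uniform, which suffices.

Let $\ell\ge2$. The copies have the same cells at times $p+1,\dots,n$, and the same $\nu_j$ for $p<j<n$. Let $j_0$ and $j_1$ be the first and last times in $[p+1,n]$ which are good for both. Then $j_1-j_0\ge\ell-2-\Delta$, and $J_{j_1}=J_{j_1}'$ is a long cell $I$.

For $z\in I$, take the two orbits having the respective records at time $j_1$, with $x_{j_1}=x_{j_1}'=z$. Their difference $\eta_j$ obeys the recursion in (\ref{eq:variation}) for $j_0\le j<j_1$. Hence the Wronskian $|\eta_{j-1}K_j-\eta_jK_{j-1}|$ is constant for $j_0\le j\le j_1$, and so
\begin{equation}
|\eta_{j_1-1}|\le2M_{j_0}/|K_{j_1}|.
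\label{eq:wronskian}
\end{equation}
By (\ref{eq:growth}),
\[
D:=\sup_I|\rho_{j_1}-\rho_{j_1}'|\le2k^{-(1-5\eps)(\ell-2)+3\Delta}.
\]
Step $n$ uses rule (2), so $\pi_n\le|Y_n\triangle Y_n'|/|Y_n|$. If $\Delta=0$, then $j_1=n$ and $\pi_n\le2Dk^{-1/2+5\eps}\le k^{-\ell/5}$.

Suppose finally that $\Delta\ge1$. Then $\ell\ge500$ and $D\le k^{-0.98\ell}$. Put $\Gamma=k^{\ell/200}$, which exceeds each of $\Lambda^{\Delta+1}$, $k^{1/2}$ and $4\Delta$.

Let $j_1<j\le n+1$. Cleanness and (\ref{eq:K}) show that the suffix of $t_0\cdots t_{j-1}$ of any length $l$ has $|K|\ge k^{0.9l-\ell/1000}$. Summing (\ref{eq:telescope}) from the empty suffix gives $|r_j|\le\Gamma$. Since $j-j_1\le\Delta+1$, it follows from (\ref{eq:growth}) that
\begin{equation}
\Gamma^{-2}\le|K_j/K_{j_1}|\le\Gamma .
\label{eq:slopebounds}
\end{equation}

Continue both orbits from $z\in I$, using the affine formulae for their common cells and integers, and omitting the final reduction by $\nu_n$. This defines affine functions $x_j(z)$ and $x_j'(z)$ on all of $I$, for $j_1<j\le n+1$. They differ by at most $\Gamma D$. Let $E$ be the interval of $z$ for which $x_j(z)$ lies in the common cell for every $j_1<j\le n$, and define $E'$ similarly. Then $Y_n=x_{n+1}(E)$ and $Y_n'=x_{n+1}'(E')$.

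If $z\in E\triangle E'$, some $x_j(z)$ is within $\Gamma D$ of an endpoint of its cell. By (\ref{eq:slopebounds}),
\[
|E\triangle E'|\le4\Delta\Gamma^3D\le\Gamma^4D,\qquad|Y_n\triangle Y_n'|\le\Gamma^5D+2\Gamma D\le\Gamma^6D.
\]
There is a good time $j_2$ with $n<j_2\le j_1+\Delta+1$. The long cell $J_{j_2}$ lies in an image of $E$ under an affine map of slope at most $\Gamma$ in modulus. Thus $|E|\ge\Gamma^{-2}$, and $|Y_n|\ge\Gamma^{-4}$. Altogether $\pi_n\le\Gamma^{10}D\le k^{-\ell/5}$.
\end{proof}

\noindent{\em Late failures.} Work on the event that both copies satisfy (\ref{eq:typical}), whose complement has probability at most $4k^{-4\eps T}$. The unclean blocks are covered by intervals on which the mean of $\delta_j+\delta_j'$ exceeds $1/1000$. Passing to a subcover of overlap at most two shows that their total length is at most $2000\cdot80\eps N\le T/100$. So if some step $n\ge2n_0$ fails, the clean blocks have total length at least $T/4$.

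There are at most $3^T$ families of disjoint intervals of steps. Fix one, with right endpoints $n_i$ and lengths $\ell_i$. By successive conditioning, the probability that every step $n_i$ fails while $\pi_{n_i}\le k^{-\ell_i/5}$ is at most $\prod_ik^{-\ell_i/5}$. Lemma~\ref{lemma:clean} therefore shows that, outside a further event of probability $3^Tk^{-T/20}$, all steps from $2n_0$ to $T-1$ succeed.

\medskip\noindent{\em Conclusion.} The draws at step $T-1$ determine points $\xi=(x_{T-1},x_T)$ and $\xi'=(x_{T-1}',x_T')$. On the event just described, $x_T=x_T'$. The argument for (\ref{eq:wronskian}), applied between times $2n_0+1$ and $T$, gives
\[
|\xi-\xi'|\le2\Lambda^{2n_0+1}/|K_T|\le k^{-T/4}.
\]

Let $\bar\varphi$ be the conditional mean of $\varphi(x_{-1},x_0)$ given the record at time $n_0$. Under (\ref{eq:typical}), that record confines $x_0$ to an interval of length at most $k^{-T/4}$. So replacing $\varphi$ by $\bar\varphi$ changes the correlation by at most $Ck^{-4\eps T}\|\varphi\|_{C^1}\|\psi\|_{C^1}$.

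In the coupled process, $(\bar\varphi,\xi)$ has the same law as $(\bar\varphi,f^T(x_{-1},x_0))$. The point $\xi'$ is uniform, and independent of the first copy's record at time $n_0$. The modified correlation is therefore
\[
\mathbb E\bigl[\bar\varphi\,\bigl(\psi(\xi)-\psi(\xi')\bigr)\bigr],
\]
whose modulus is at most $C\bigl(k^{-4\eps T}+3^Tk^{-T/20}+k^{-T/4}\bigr)\|\varphi\|_{C^1}\|\psi\|_{C^1}$. For large $k$, the two errors together are below $k^{-\eps T}\|\varphi\|_{C^1}\|\psi\|_{C^1}$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{bal} S. Balasuriya, Local stable and unstable manifolds and their control in nonautonomous finite-time flows, arXiv:1601.00997 (2016).

\bibitem{bpg} S. Balasuriya and K. Padberg-Gehle, Nonautonomous control of stable and unstable manifolds in two-dimensional flows, arXiv:1308.1165 (2013).

\bibitem{bc} M. Benedicks and L. Carleson, The dynamics of the H\'enon map, {\em Ann. of Math.} 133 (1991).

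\bibitem{bcg} A. Blumenthal, M. Coti Zelati and R. S. Gvalani, Exponential mixing for random dynamical systems and an example of Pierrehumbert, arXiv:2204.13651 (2022).

\bibitem{carleson} L. Carleson, The dynamics of non-uniformly hyperbolic systems in two variables, {\em Proc. International Congress of Mathematicians}, Kyoto (1990).

\bibitem{cm} N. Chernov and R. Markarian, {\em Chaotic Billiards}, American Mathematical Society (2006).

\bibitem{cooperman} W. Cooperman, Exponential mixing by shear flows, arXiv:2206.14239 (2022).

\bibitem{duarte} P. Duarte, Plenty of elliptic islands for the standard family of area preserving maps, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994).

\bibitem{elm} T. M. Elgindi, K. Liss and J. C. Mattingly, Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\T^2$, arXiv:2304.05374 (2023).

\bibitem{ez} T. M. Elgindi and A. Zlato\v s, Universal mixers in all dimensions, arXiv:1809.09614 (2018).

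\bibitem{fs} J. Fr\"ohlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, {\em Comm. Math. Phys.} 88 (1983).

\bibitem{gl} A. Giorgilli and V. F. Lazutkin, Some remarks on the problem of ergodicity of the standard map, {\em Phys. Lett. A} 272 (2000).

\bibitem{jakobson} M. V. Jakobson, Absolutely continuous invariant measures for one-parameter families of one-dimensional maps, {\em Comm. Math. Phys.} 81 (1981).

\bibitem{jz} N. Jiang and W. Zhang, A smooth autonomous flow with exponential mixing on the three-torus, arXiv:2610.15717 (2026).

\bibitem{ls} Z. Liu and Y. Shi, Quantitative exponential mixing for the randomized Chirikov standard map, arXiv:2605.20702 (2026).

\bibitem{msw} J. Myers Hill, R. Sturman and M. C. T. Wilson, Exponential mixing by orthogonal non-monotonic shears, {\em Physica D} 434 (2022).

\bibitem{openai} OpenAI, Positive metric entropy for the standard map at large parameters, preprint, github.com/openai/math (2026).

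\bibitem{pss} Y. Pesin, S. Senti and F. Shahidi, Area preserving surface diffeomorphisms with polynomial decay of correlations are ubiquitous, arXiv:2003.08503 (2020).

\bibitem{pierre} R. T. Pierrehumbert, Tracer microstructure in the large-eddy dominated regime, {\em Chaos Solitons Fractals} 4 (1994).

\bibitem{slij} S. Slijep\v cevi\'c, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361 (2026).

\bibitem{young97} L.-S. Young, Lyapunov exponents for some quasi-periodic cocycles, {\em Ergodic Theory Dynam. Systems} 17 (1997).

\bibitem{young99} L.-S. Young, Recurrence times and rates of mixing, {\em Israel J. Math.} 110 (1999).

\end{thebibliography}

\end{document}
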